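\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\pr}{\noindent{\bf Proof:}\quad}
\newcommand{\re}{\noindent{\bf Remark:}\quad}
\newcommand{\QED}{\hfill$\Box$\bigskip}
\newcommand{\ep}{\epsilon}
\newcommand{\La}{\Lambda}
\newcommand{\g}{\gamma}
\newcommand{\bE}{{\bf E}}
\newcommand{\bP}{{\bf P}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cR}{{\cal R}}
\newcommand{\cW}{{\cal W}}

\begin{document}

\title{Sine-Gordon on a slope}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Pokrovsky-Talapov law for the two dimensional lattice sine-Gordon model at low temperature and large activity. The result includes the discrete Gaussian model, which is the case of infinite activity, and it also holds for the solid-on-solid model. A small slope $s$ in any direction costs free energy $\tau s+\pi^2s^3/6\kappa+o(s^3)$, where $\tau$ and $\kappa$ are the tension and stiffness of one step. It follows that the soliton density vanishes as a square root at the commensurate-incommensurate transition, that the equilibrium crystal leaves its facet with exponent $3/2$, and that the jump of its Gaussian curvature is universal.
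\end{abstract}

\tableofcontents

\section{Introduction}

The sine-Gordon model on a finite set $\La\subset{\bf Z}^2$ has the partition function
\begin{equation}
Z=\int\exp\Big(\zeta\sum_p\cos\phi_p-\frac1{2\beta}\sum_{\langle pq\rangle}(\phi_p-\phi_q)^2\Big)\prod_p d\phi_p .
\end{equation}
With a smooth cutoff in place of the lattice, Dimock and Hurd \cite{DH} showed that the weakly coupled model is free at long distances if $\beta>8\pi$ and free at short distances if $\beta<8\pi$. At long distances and small $\beta$ neither description applies, since the cosine locks the field in one of its wells.

The locked phase can end in two ways. Raising $\beta$ leads to the Kosterlitz-Thouless transition. Forcing a slope on the field leads to the commensurate-incommensurate transition, where the system fills with long {\it steps}, or solitons, across which $\phi$ changes by $2\pi$. Our purpose is to determine the critical behavior at this second transition.

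Write $\phi=2\pi(h+\xi)$ with $h$ an integer and $-1/2\le\xi<1/2$. To impose a slope $u\in{\bf R}^2$ we set $h_p=\lfloor u\cdot p+1/2\rfloor$ for $p\notin\La$. Up to a constant factor per site the partition function is then
\begin{equation}\label{Z}
Z_\La(u)=\sum_h\int\prod_{\langle pq\rangle}W(h_p-h_q,\xi_p-\xi_q)\prod_p d\nu(\xi_p),
\end{equation}
where the bonds $\langle pq\rangle$ are those meeting $\La$, the probability measure $\nu$ is proportional to $e^{\zeta\cos2\pi\xi}d\xi$, and
\begin{equation}
W(k,t)=\ep^{(k+t)^2},\qquad \ep=e^{-2\pi^2/\beta}.
\end{equation}
For $\zeta=\infty$ we take $\nu=\delta_0$, which gives the discrete Gaussian model. The choice $W(k,t)=\ep^{|k|}$ gives the solid-on-solid model. In each case the free energy
\begin{equation}
\sigma(u)=-\lim_{\La\to{\bf Z}^2}|\La|^{-1}\log Z_\La(u)
\end{equation}
exists, is convex, and has the symmetries of the lattice (Lemma \ref{limit}).

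Let $n_\theta=(-\sin\theta,\cos\theta)$. The main result is the following.

\begin{theorem}\label{main}
Let $\ep$ be sufficiently small. Consider the sine-Gordon model with $\zeta_0(\ep)\le\zeta\le\infty$, where $\zeta_0(\ep)$ is sufficiently large, or the solid-on-solid model. Then there is a positive real analytic function $\tau(\theta)$ with $\kappa=\tau+\tau''>0$ such that as $s\downarrow0$, uniformly in $\theta$,
\begin{equation}\label{PT}
\sigma(s\,n_\theta)=\sigma(0)+\tau(\theta)\,s+\frac{\pi^2}{6\kappa(\theta)}\,s^3+o(s^3).
\end{equation}
\end{theorem}

Here $s$ is the density of steps, $\tau$ is the free energy of a step per unit length, and $\kappa$ is its stiffness. There is no term of order $s^2$, and the cubic term is exactly the kinetic energy of free fermions of mass $\kappa$ at density $s$.

To see the transition, replace $\nabla\phi$ in the action by $\nabla\phi-\beta a/2\pi$, where $a\in{\bf R}^2$ is the misfit, and let the slope adjust. The relevant free energy is
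\begin{equation}\label{F}
F(a)=\sigma(0)+\sup_u\,[\,a\cdot u-\sigma(u)\,].
\end{equation}
We call a maximizer $u$ an {\it equilibrium slope}. The graph of $F$ is also the equilibrium crystal shape. The commensurate phase $\{F=0\}$ is its facet.

\begin{theorem}\label{facet}
Under the same hypotheses the facet is bounded by the analytic curve $a_\theta=\tau n_\theta+\tau'n_\theta'$, whose radius of curvature is $\kappa(\theta)$. Let $a=a_\theta+d\,n_\theta$ and let $u$ be an equilibrium slope. Then as $d\downarrow0$, uniformly in $\theta$,
\begin{equation}\label{edge}
F(a)\sim\frac{2\sqrt{2\kappa(\theta)}}{3\pi}\,d^{3/2},\qquad |u|\sim\frac{\sqrt{2\kappa(\theta)}}{\pi}\,d^{1/2}.
\end{equation}
The set of $a$ having an equilibrium slope with $0<|u|\le s$ has area asymptotic to $\pi^2\cdot\pi s^2$ as $s\downarrow0$.
\end{theorem}

The last statement says that the Gaussian curvature of the crystal, averaged over a thin collar, jumps from $0$ to $\pi^{-2}$ at the edge of the facet. This value depends neither on the model nor on the temperature.

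One expects (\ref{PT}) throughout the locked phase. We do not prove this. In particular we do not reach the small activities of \cite{DH}, and we do not treat the three dimensional Ising crystal.

\bigskip

We turn to earlier work. The cubic law was predicted by Gruber and Mullins \cite{GM} for crystal surfaces and by Pokrovsky and Talapov \cite{PT} for the sine-Gordon model. The universal curvature jump was predicted by Akutsu, Akutsu and Yamamoto \cite{AAY}. The linear term in (\ref{PT}), and with it the facet, has long been understood at low temperature \cite{BEF}, \cite{MS}, \cite{CMT}. For its relation to the roughening transition see Durand and Lammers \cite{DL}. Bodineau, Schonmann and Shlosman \cite{BSS} discuss the exponent $3/2$ as an open problem at positive temperature.

The law is known in exactly solvable cases, notably the Ising crystal in the zero temperature limit \cite{CK} and dimer models \cite{KOS}. Recently Giuliani, Mastropietro, Renzi and Toninelli \cite{GMRT} have studied the rough-to-frozen transition in non-integrable dimer models, and Laslier and Lubetzky \cite{LL} have obtained Gaussian fluctuations for tilted interfaces by comparison with tilings. To our knowledge the cubic term, or even its order of magnitude, had not been established for any of the models in Theorem \ref{main}.

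The difficulty is that steps overhang, that they interact through the fluctuations between them, and that this interaction need not be repulsive. Moreover the number of steps goes to infinity before their density goes to zero. Our description of a single step follows Dobrushin, Koteck\'y and Shlosman \cite{DKS} and the Ornstein-Zernike method of \cite{CIV}. The competition between attraction and entropy was studied for one contour and a wall by Ioffe, Shlosman and Toninelli \cite{IST}. The strategy of reducing to finitely many particles and comparing with free fermions is familiar from the dilute Bose gas in one dimension \cite{ARS}. What we add is a way to carry it out for steps. We bound the attraction by a functional that is additive in time and control it by a supermartingale. We then cut the system into groups of $M$ steps held together by a pressure, and use two staggered cuttings so that no interaction is lost.

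Throughout, $C,c$ denote positive constants. They are independent of all parameters unless we say otherwise.

\section{Estimates on the steps}

In this section we compare $Z_\La(u)$ with an expectation over independent random steps. The only property of the weights that we use is
\begin{equation}\label{W}
\|\ep^{-|k|}W(k,\xi-\xi')-1\|\le\ep^4\quad(|k|\le1),\qquad
\|(\ep^{-|k|}W(k,\xi-\xi')-1)_+\|\le\ep^4\quad(k\in{\bf Z}),
\end{equation}
in the norm of $L^4(\nu\times\nu)$. This is clear for the solid-on-solid model. For sine-Gordon and $|k|\ge3$ it follows from $(|k|-1)^2\ge|k|$. For $|k|\le2$ it holds when $\zeta$ is large, because $\nu\to\delta_0$.

\subsection{Steps}

Write sites as $p=(t,x)$ and call $t$ the time. Take $u=w^{-1}(-v,1)$ with $|v|\le3/2$ and $w\ge10$, and take
\begin{equation}
\La=\{(t,x):\ 1\le t\le L-1,\ \ 0<x-vt<nw\}.
\end{equation}
There will be $n$ steps, with mean velocity $v$ and mean spacing $w$. We work in the strip $0\le t\le L$. Off $\La$ we put $h=\bar h$, where $\bar h$ is $\lfloor u\cdot p+1/2\rfloor$ truncated to $[0,n]$. The truncation does not affect (\ref{Z}).

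Cut every plaquette into two triangles by its rising diagonal. A {\it step} $\g$ is a chain of distinct triangles in the strip, consecutive ones sharing a side, which enters through a bond in column $0$ and leaves through a bond in column $L$. It passes through each plaquette at most twice. Each passage ends with a {\it move} across a bond, to the right, to the left, up or down, and $|\g|$ is the number of moves. Let $U(\g)$ be the set of sites above $\g$, and let $x(t)$ be the height of the lowest site of $U(\g)$ in column $t$.

A family $\g=(\g_1,\dots,\g_n)$ is {\it ordered} if $U(\g_1)\supset\dots\supset U(\g_n)$. It is {\it admissible} if in addition the staircase $\hat h=\sum_i1_{U(\g_i)}$ equals $\bar h$ off $\La$. An admissible family has prescribed endpoints and satisfies
\begin{equation}\label{confine}
|x_i(L)-x_i(0)-vL|\le1,\qquad x_1(t)\le\dots\le x_n(t)\le x_1(t)+nw+1.
\end{equation}

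Given $h$ and $1\le i\le n$, the sides of triangles that join $\{h\ge i\}$ to $\{h<i\}$ are crossed by disjoint closed chains and by one step $\g_i$. Take the cluster of $\{h<i\}$ in the triangulation that contains the bottom of the strip. Then $U(\g_i)$ is the top component of its complement. These clusters increase with $i$, so the steps of $h$ form an admissible family.

Conversely, fix an admissible family and put $\eta=h-\hat h$. A side $pq$ with $\hat h_p>\hat h_q$ is crossed by exactly those $\g_i$ with $\hat h_q<i\le\hat h_p$. Hence $\g$ is the family of steps of $h$ if and only if
\begin{equation}\label{sign}
\eta_p\ge0\ge\eta_q\qquad\mbox{for every side $pq$ with }\hat h_p>\hat h_q .
\end{equation}
Let $Z(\g)$ be the contribution of these $h$ to $Z_\La(u)$. Define $\bar Z(\g)$ in the same way, but with $W(k,\cdot)$ replaced by $\max\{W(k,\cdot),\ep^{|k|}\}$ on bonds crossed by two or more steps. Then $Z(\g)\le\bar Z(\g)$, with equality if no two steps share a plaquette.

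\subsection{Cluster expansion}

Divide the weight of each bond in $\bar Z(\g)$ by $\ep^{|\nabla\hat h|}$. By (\ref{sign}) we have $|\nabla h|=|\nabla\hat h|+|\nabla\eta|$. So by (\ref{W}) the quotient has norm at most $2\ep^{|\nabla\eta|}$ where $\nabla\eta\ne0$, and it has the form $1+f$ with $\|f\|\le\ep^4$ where $\nabla\eta=0$.

Expand the product of the factors $1+f$. Call a bond {\it marked} if $\nabla\eta\ne0$ on it or if its $f$ is selected. Attach to each marked bond the six plaquettes containing one of its ends, and link two marked bonds if these sets overlap. A {\it polymer} $K$ is a linked class of marked bonds together with the values of $\nabla\eta$ on them. Its {\it support} is the union of the attached plaquettes, and $|K|$ is their number.

All marked bonds of a plaquette lie in one polymer. Therefore $\eta=\sum_K\eta^K$, where $\eta^K$ vanishes off $\La$ and has gradient $\nabla\eta$ on $K$ and zero elsewhere.

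\begin{lemma}\label{local}
Condition (\ref{sign}) holds for $\eta$ if and only if each $\eta^K$ satisfies it on the plaquettes in the support of $K$.
\end{lemma}

\pr Assume (\ref{sign}) and follow a step from left to right. We claim that on each plaquette $P$ it visits, all $\eta^K$ vanish except possibly the one whose support contains $P$. This implies the local conditions. The claim is true for the first plaquette, since the entrance bond lies off $\La$. Suppose the step moves from $P$ to $P'$ across the bond $e$. If $\nabla\eta\ne0$ on $e$, then $P$ and $P'$ lie in the support of the same polymer, and all other $\eta^K$ vanish on $e$. If $\nabla\eta=0$ on $e$, then $\eta=0$ on $e$ by (\ref{sign}), so all $\eta^K$ vanish on $e$. In either case the claim follows for $P'$, because $\eta^K$ is constant on any plaquette outside its support.

Now assume the local conditions. Along a stretch of a step outside the support of $K$ the function $\eta^K$ is constant. The constant is zero, by the local condition where the stretch meets the support, or by the boundary condition if it never does. So each $\eta^K$ satisfies (\ref{sign}) everywhere, and so does their sum. \QED

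Different polymers share no site, so the $\xi$ integrals factor and
\begin{equation}
\bar Z(\g)=\ep^{\sum_i(|\g_i|-1)}\sum_{\{K_j\}}\prod_jz_\g(K_j),
\end{equation}
where the supports of the $K_j$ are disjoint. By Lemma \ref{local} the activity $z_\g(K)$ depends only on the passages of the steps through the support of $K$. Split the bonds into four families, each without common sites, and use H\"older's inequality. This bounds $|z_\g(K)|$ by a product $\bar z(K)$ of factors $2\ep^{|\nabla\eta|}$ and $\ep^4$. Every polymer contains an $f$ or at least four bonds with $\nabla\eta\neq0$. Hence for small $\ep$ and any plaquette $P$
\begin{equation}\label{KPcond}
\sum_{K\ni P}\bar z(K)e^{6|K|}\le C\ep^4\le\ep^3 .
\end{equation}

We use the theorem of Koteck\'y and Preiss \cite{KP} in the following form. Under (\ref{KPcond}) the logarithm of the polymer sum is $\sum_X\Phi(X)$, where $X$ runs over finite connected sets of plaquettes. The term $\Phi(X)$ depends only on the activities of polymers supported in $X$. It satisfies $|\Phi(X)|\le\psi(X)$ for a translation invariant $\psi$, determined by $\bar z$, with
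\begin{equation}\label{psi}
\sum_{X\ni P}\psi(X)e^{5|X|}\le\ep^3 .
\end{equation}

For a single step $\g$ and a set $X$ in the strip, let $\Phi_\g(X)$ be this term computed without reference to $\La$, and let $\Phi_0(X)$ be the term with no step. Let $N(X,\g)\le2|X|$ be the number of passages of $\g$ through $X$, and put
\begin{equation}
\varphi(X,\g)=\Phi_\g(X)-\Phi_0(X)+2\psi(X)N(X,\g).
\end{equation}
Then $0\le\varphi\le6|X|\psi(X)$, and $\varphi=0$ unless $X$ meets $\g$. With $\bar\ep=\ep\exp(-2\sum_{X\ni P}\psi(X))$ we define the weight of a step and the attraction of two steps by
\begin{equation}\label{q}
q(\g)=\bar\ep^{\,|\g|}\exp\Big(\sum_{X\subset{\rm strip}}\varphi(X,\g)\Big),\qquad
J(\g,\g')=12\ep^3\sum_{P\in\g,\,P'\in\g'}e^{-|P-P'|}.
\end{equation}
Here $|P-P'|$ is the $\ell^1$ distance. For a family put $J=\sum_{i<n}J(\g_i,\g_{i+1})$.

\begin{lemma}\label{factor}
For an admissible family, with $C$ depending on $\ep$,
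\begin{equation}
\Big|\log\frac{\bar Z(\g)}{Z_\La(0)}-\sum_i\log q(\g_i)\Big|\le J+C(L+nw).
\end{equation}
\end{lemma}

\pr The sum of $\psi(X)N(X,\g_i)$ over all $X$ in the plane is $|\g_i|\sum_{X\ni P}\psi(X)$. So, apart from $n\log\ep$, the difference to be estimated is a sum over $X$. If $X$ meets $k$ steps, its contribution is at most $6k|X|\psi(X)$. Call $X$ interior if all its sites lie in $\La$. An interior $X$ with $k\le1$ contributes nothing.

A connected set in the strip that meets $\g_i$ and $\g_j$ meets every $\g_l$ with $i<l<j$. Indeed it contains sites both inside and outside $U(\g_l)$, so $1_{U(\g_l)}$ is nonconstant on one of its plaquettes. Let $k'$ be the number of $i$ such that $X$ meets both $\g_i$ and $\g_{i+1}$. It follows that $k\le2k'$ for interior $X$ with $k\ge2$. For arbitrary $X$ we get $k\le|X|+k'$, by treating separately each component of its part in the strip.

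The terms with $k'$ add up to at most $J$, by (\ref{psi}) and because a set containing $P,P'$ has $|X|\ge|P-P'|$. What remains is the sum of $6|X|^2\psi(X)$ over sets that meet a step and are not interior. Such a set contains a plaquette with sites both in $\La$ and off $\La$, so the sum is at most $C(L+nw)$. \QED

\subsection{Renewal}

In (\ref{q}) write $e^\varphi=1+(e^\varphi-1)$ and expand. This decorates $\g$ with a collection of sets $X$ that meet it, and gives the decorated step the nonnegative weight
\begin{equation}
\rho=\bar\ep^{\,|\g|}\prod_X(e^{\varphi(X,\g)}-1).
\end{equation}
Cut the decorated step at every column which $\g$ crosses exactly once and which no decoration straddles. The weight factors over the resulting {\it pieces}, and any sequence of pieces can be laid end to end. A piece $\omega$ has a duration $T\ge1$, a rise $H\in{\bf Z}$, and a size $|\omega|$, which is its number of moves plus $\sum_X|X|$.

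\begin{lemma}\label{renewal}
Let $\bar\ep e^{|\alpha|}\le2/3$. There is a unique $g=g(\alpha)$ such that $\bP(\omega)=\rho(\omega)e^{\alpha H+gT}$ is a probability measure on pieces modulo translation. It is analytic in $\alpha$ and satisfies $1/4\le\bar\ep e^g\le2$. We have
\begin{equation}\label{tails}
\bE\,e^{|\omega|/10}\le C,\qquad\bE\,[e^{|\omega|/10};\,T\ge2]\le C\ep^2 .
\end{equation}
The velocity $v=\bE H/\bE T$ increases with $\alpha$, and its range contains $[-3/2,3/2]$. With
\begin{equation}
D=\bE(H-vT)^2/\bE T,\qquad G(v)=g+\alpha v,
\end{equation}
the function $G$ is positive and analytic, and $G''=1/D$.
\end{lemma}

\pr Let $y=\bar\ep e^g\in[1/4,2]$. The factor $\bar\ep^{|\g|}e^{\alpha H+gT}$ gives weight $y$ to a right move, $\bar\ep^2/y$ to a left move, and $\bar\ep e^{\pm\alpha}$ to the vertical moves.

Suppose a piece has $r$ right moves and $l$ left moves, so that $T=r-l$. Each of its $T-1$ inner columns is crossed by a left move or straddled by a decoration. Hence $r\le1+2l+\sum|X|$, and we may insert the factor $20^{1+2l+\sum|X|-r}\ge1$ into any upper bound. We insert $e^{|\omega|/10}$ as well. By (\ref{psi}) the sum over decorations is then at most $e^{C\ep^3|\g|}$. The total weight of the four possible moves is at most
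\begin{equation}
e^{1/10+C\ep^3}\Big(\frac23+\frac1{10}+C\ep\Big)<\frac9{10}.
\end{equation}
Summing over all sequences of moves gives $\sum\rho\,e^{\alpha H+gT+|\omega|/10}\le C$. The same estimate shows that pieces with a left move or a decoration contribute at most $C\ep^2$.

The remaining pieces are the {\it simple} ones. They consist of a vertical run followed by a right move, so $T=1$, and their weight is $y\bar\ep^{|H|}e^{\alpha H}$. The total mass of all pieces is thus $y(1-\bar\ep e^{|\alpha|})^{-1}+O(\ep)$. It increases with $y$, is below $1$ at $y=1/4$, and is above $1$ at $y=2$. This gives $g$ and (\ref{tails}), and the implicit function theorem gives analyticity.

Differentiating the normalization we find $g'=-v$ and $g''=-D<0$. At the ends of the range of $\alpha$ we have $v=\pm2+O(\ep)$. Finally $G(v)=\max_\alpha(g(\alpha)+\alpha v)\ge g(0)>0$, $G'=\alpha$ and $G''=1/D$. \QED

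\subsection{Summary}

Given $v$, choose $\alpha$ as in Lemma \ref{renewal}. A {\it random step} is an infinite sequence of independent pieces with law $\bP$, laid end to end from a given height $x(0)$. It is {\it cut at} $t$ if one of its pieces ends at time $t$.

Take $n$ independent random steps with the initial heights prescribed by $\bar h$. Let $\cA$ be the event that all are cut at $L$ and that their parts in the strip form an admissible family. Let $\cA'\subset\cA$ be the event that moreover no two of them share a plaquette there.

\begin{theorem}\label{summary}
With $C$ depending on $\ep$,
\begin{equation}
e^{-C(L+nw)}\,\bE[1_{\cA'}e^{-J}]\ \le\ e^{nLG(v)}\,\frac{Z_\La(u)}{Z_\La(0)}\ \le\ e^{C(L+nw)}\,\bE[1_\cA e^{J}].
\end{equation}
\end{theorem}

\pr Sum Lemma \ref{factor} over admissible families, using $Z(\g)\le\bar Z(\g)$ and the case of equality. The weight $q(\g_i)$ is the probability of $\g_i$ times $e^{-gL-\alpha(x_i(L)-x_i(0))}$. By (\ref{confine}) this factor is $e^{-LG(v)}$ up to a constant. \QED

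\section{More estimates}

We now study a group of $M$ independent random steps. The main point is that their attraction is too weak to overcome the cost of keeping them ordered.

\subsection{Blocks}

Let $0=t_0<t_1<\cdots$ be the times at which all $M$ steps are cut. The part of the group between consecutive times is a {\it block}, and its size $N$ is the sum of the sizes of its pieces. Up to vertical translation of each step, the blocks are independent and identically distributed.

\begin{lemma}\label{blocks}
We have $\bE e^{cN}\le C$, with $c,C$ depending only on $M$.
\end{lemma}

\pr Attach an independent piece $\omega_{i,t}$ to each step $i$ and each time $t$, to be used if the step is cut at $t$. Put $T_t=\max_iT(\omega_{i,t})$, $r_0=0$ and $r_{t+1}=\max(r_t,T_t)-1$. All steps are cut whenever $r_t=0$. By (\ref{tails}),
\begin{equation}
\bE[e^{r_{t+1}/10}\,|\,r_t]\le e^{-1/10}(e^{r_t/10}+CM).
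\end{equation}
So the chain $r_t$ returns to a fixed bounded set after a time with exponential tails. From that set it reaches $0$ in a bounded time with probability bounded below, since all $T_t$ may equal $1$. Hence $t_1$ has exponential tails. Finally $N>k$ requires either $t_1>ck$ or $\sum_{t\le ck}\sum_i|\omega_{i,t}|>k$. For small $c$ the second event is exponentially unlikely as well. \QED

\subsection{Attraction}

First take $M=2$, and speak of {\it pair blocks}. Let $Y=x_2-x_1$ be the gap at the beginning of a pair block, and for $Y\ge0$ define
\begin{equation}
\chi(Y,N)=C_1\ep^3N\min\Big(1,\frac N{Y+1}\Big)^4 .
\end{equation}

\begin{lemma}\label{additive}
If the constant $C_1$ is large enough, any two ordered steps that are cut at $L$ satisfy
\begin{equation}
J(\g_1,\g_2)\le\sum_m\chi(Y_m,N_m),
\end{equation}
where the sum is over their pair blocks in $[0,L]$.
\end{lemma}

\pr Let $P\in\g_1$ lie in block $k$, let $P'\in\g_2$ lie in block $l$, and put $r=|P-P'|$. Then $r\ge|k-l|$. Assign $(P,P')$ to a block $m$ of largest size among those from $k$ to $l$. Across these blocks each step changes height by at most $(r+1)N_m$. Therefore $Y_m+1\le3(r+1)N_m$, and
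\begin{equation}
e^{-r}\le C(r+1)^{-4}e^{-r/2}\le C\min\Big(1,\frac{N_m}{Y_m+1}\Big)^4e^{-r/4}e^{-|k-m|/4}.
\end{equation}
Fix $m$. Sum over $P'$, then over the at most $N_k\le N_m$ plaquettes $P$ in block $k$, and then over $k$. \QED

For a group of $M$ steps let $\cR_t$ be the event that all are cut at $t$ and that they are ordered on $[0,t]$. On this event let $V_t$ be the sum of $\chi$ over all neighboring pairs in the group and all their pair blocks in $[0,t]$. This functional dominates the attraction, and unlike $J$ it is additive when we split at a time $t_k$.

\begin{lemma}\label{nopin}
Let $\ep$ be sufficiently small, independently of $M$. Let $t$ be either a fixed time or one of the times $t_k$. Then for all initial heights
\begin{equation}
\bE[1_{\cR_t}e^{8V_t}]\le2^M.
\end{equation}
\end{lemma}

\pr Begin with one pair. Put $f(Y)=2-(Y+1)^{-1}$ for $Y\ge0$ and $f(Y)=0$ for $Y<0$. The change $\Delta$ of the gap over a pair block has a symmetric law. Using two simple pieces we see that $\bP(\Delta=1)\ge c\ep$.

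Let $Y\ge0$. For every $j\ge0$ we have $f(Y+j)+f(Y-j)\le2f(Y)$. This follows from concavity if $j\le Y$, and from $f(Y)\ge1$ otherwise. For $j=1$ the difference of the two sides is at least $\frac12(Y+1)^{-3}$. Thus
\begin{equation}
\bE f(Y+\Delta)\le f(Y)-c\ep(Y+1)^{-3}.
\end{equation}
On the other hand, Lemma \ref{blocks} with $M=2$ gives
\begin{equation}
\bE[e^{16\chi(Y,N)}-1]\le\frac{C\ep^3}{(Y+1)^4}\,\bE[N^5e^{C\ep^3N}]\le\frac{C\ep^3}{(Y+1)^4}.
\end{equation}
Since $f\le2$, for small $\ep$ these combine to
\begin{equation}\label{super}
\bE[e^{16\chi(Y,N)}f(Y+\Delta)]\le f(Y).
\end{equation}

For a given pair and time $t$, run through all pair blocks that begin before $t$. Multiply their factors $e^{16\chi}$ and multiply by $f$ of the final gap. Set the result to zero if any of the gaps was negative.

The pairs $(1,2),(3,4),\dots$ are independent. Let the filtration at time $t$ reveal their pair blocks that begin before $t$, together with the pieces of any unpaired step that begin before $t$. By (\ref{super}) the product of the above quantities over these pairs is a nonnegative supermartingale, with initial value at most $2^{M/2}$. Each $t_k$ is a stopping time. On $\cR_t$ the product dominates the exponential of $16$ times the contribution of these pairs to $V_t$. The same holds for the pairs $(2,3),(4,5),\dots$. Optional stopping and the Schwarz inequality finish the proof. \QED

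From now on $\ep$ is fixed, and constants may depend on $\ep$ and $M$.

\subsection{Diffusive limit}

To obtain uniformity in the direction, we let $w\to\infty$ along a sequence, with $v$ allowed to depend on $w$ and to converge. Let $D$ now denote the limiting value, and put
\begin{equation}
A=\pi^2D/6,\qquad\mu=\bE t_1 .
\end{equation}

\begin{lemma}\label{donsker}
Fix $M$ and $R>0$, and let $m=\lceil Rw^2/\mu\rceil$. As $w\to\infty$ the processes
\begin{equation}
w^{-1}\big(x_i(\lfloor w^2t\rfloor)-x_i(0)-vw^2t\big),\qquad1\le i\le M,
\end{equation}
converge in law, locally uniformly in $t$, to independent Brownian motions of variance $Dt$. Furthermore $t_m/w^2\to R$ in probability, and $\bE e^{bt_m/w^2}$ stays bounded for each $b$. With probability tending to one, the first $m$ blocks all have size at most $w^{1/4}$.
\end{lemma}

\pr The variables $H-vT$ are centered and have uniform exponential moments, and their laws depend continuously on $v$. Apply Donsker's theorem to their partial sums and the law of large numbers to the durations. Within a piece, $x_i(t)$ changes by at most the size of the piece. The other statements follow from Lemma \ref{blocks}, since $t_m$ is a sum of $m$ independent copies of $t_1$. \QED

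The increments do not depend on the initial heights. By Skorokhod's representation we may therefore assume that this convergence holds in probability, with errors independent of the initial heights.

\section{The lower bound}

We bound the free energy from below. For a group of $M\ge3$ steps, let
\begin{equation}
S_t=\sum_{t'=0}^{t-1}\big(x_M(t')-x_1(t')\big)
\end{equation}
be the area it occupies up to time $t$. We apply to the group the pressure $2Aw^{-3}$.

\begin{lemma}\label{group}
Let $0<\Gamma<3A(M-2)$. For large $w$, all $L$, and all initial heights,
\begin{equation}
\bE[1_{\cR_L}\exp(2V_L-2Aw^{-3}S_L)]\le CL\,e^{-\Gamma L/w^2},
\end{equation}
where $C$ may also depend on $\Gamma$.
\end{lemma}

\pr Define
\begin{equation}
\cW_k=1_{\cR_{t_k}}\exp\big(2V_{t_k}-2Aw^{-3}S_{t_k}+\Gamma t_k/w^2\big).
\end{equation}
This is a product of factors, one for each block. Let $R$ be large and let $m=\lceil(R+1)w^2/\mu\rceil$. On $\cR_t$ we have $S_t\ge0$. So the Schwarz inequality and Lemmas \ref{nopin} and \ref{donsker} give
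\begin{equation}\label{L2}
\bE\cW_k^2\le C_R\qquad(k\le m).
\end{equation}

We claim that $\bE\cW_m\le1$ for large $w$, uniformly in the initial heights. Let $B$ be the Brownian motions of Lemma \ref{donsker}, started at $x(0)/w$. Let $Y^*$ be the minimum of $B_{i+1}(t)-B_i(t)$ over $i<M$ and $t\le R+1$. Fix a small $\delta>0$. Outside an event of probability $o(1)$ the following hold:
\begin{enumerate}
\item The first $m$ blocks have size at most $w^{1/4}$, and $R\le t_m/w^2\le R+2$.
\item The smallest gap $x_{i+1}(t)-x_i(t)$ on $[0,t_m]$ is within $\delta w$ of $wY^*$.
\item On $\cR_{t_m}$ we have $w^{-3}S_{t_m}\ge\int_0^R(B_M-B_1)\,dt-\delta$.
\end{enumerate}

Suppose they hold. If $Y^*<-\delta$, the steps are not ordered and $\cW_m=0$. If $Y^*>2\delta$, all gaps exceed $\delta w$. There are at most $C_Rw^2$ pair blocks, and each has $\chi\le C\delta^{-4}w^{-11/4}$, so $V_{t_m}=o(1)$. The event $-\delta\le Y^*\le2\delta$ has probability at most $C\delta$, because the minimum of each Brownian gap has a bounded density. On this event and on the exceptional one we use (\ref{L2}). Altogether
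\begin{equation}
\limsup_{w\to\infty}\ \sup_{x(0)}\bE\cW_m\le e^{\Gamma(R+2)+2A\delta}\,\Xi(R)+C_R\,\delta^{1/2},
\end{equation}
where
\begin{equation}\label{Xi}
\Xi(R)=\sup_{B(0)}\bE\Big[\exp\Big(-2A\int_0^R(B_M-B_1)\,dt\Big);\ B_1<\dots<B_M\mbox{ on }[0,R]\Big].
\end{equation}
By Lemma \ref{brown} we can choose $R$ so that $e^{\Gamma(R+2)}\Xi(R)<1/2$. Taking $\delta$ small then proves the claim.

The Markov property at the times $t_m,t_{2m},\dots$ and (\ref{L2}) now give $\bE\cW_k\le C$ for every $k$. On $\cR_L$ we have $L=t_k$ for some $k\le L$. So the expectation in the lemma is at most $e^{-\Gamma L/w^2}\sum_{k\le L}\bE\cW_k$. \QED

\begin{theorem}\label{lower}
We have
\begin{equation}
\liminf_{w\to\infty}w^3\big(\sigma(u)-\sigma(0)-G(v)/w\big)\ge A.
\end{equation}
\end{theorem}

\pr Divide the $n$ steps into consecutive groups in two ways. The first division is $\{1,\dots,M\}$, $\{M+1,\dots,2M\},\dots$. The second is $\{1\}$, $\{2,\dots,M+1\},\dots$. Each has at most two incomplete groups.

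For $j=1,2$ let $V^{(j)}$ be the sum of $V_L$ over the groups of the $j$th division, and let $S^{(j)}$ be the sum of $S_L$ over its complete groups. Every neighboring pair lies in a group of at least one division. So on $\cA$, by Lemma \ref{additive} and (\ref{confine}),
\begin{equation}
J\le V^{(1)}+V^{(2)},\qquad S^{(j)}\le L(nw+1).
\end{equation}
The Schwarz inequality gives
\begin{equation}
\bE[1_\cA e^J]\le e^{2Aw^{-3}L(nw+1)}\prod_{j=1,2}\bE\big[1_\cA\exp(2V^{(j)}-2Aw^{-3}S^{(j)})\big]^{1/2}.
\end{equation}
In each factor replace $\cA$ by the intersection of the events $\cR_L$ for the groups. The groups are then independent. We use Lemma \ref{group} for the complete ones and Lemma \ref{nopin} for the others. For $L$ large the result is
\begin{equation}
\bE[1_\cA e^J]\le4^M\,e^{2Aw^{-3}L(nw+1)}\big(CL\,e^{-\Gamma L/w^2}\big)^{n/M-2}.
\end{equation}

Insert this in Theorem \ref{summary}. Take $L=\lfloor nw\rfloor$ and let $n\to\infty$ at fixed $w$. Since $|\La|\sim Lnw$, we obtain for all large $w$
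\begin{equation}
\sigma(u)-\sigma(0)\ge G(v)/w+(\Gamma/M-2A)\,w^{-3}.
\end{equation}
Now let $w\to\infty$, then $\Gamma\uparrow3A(M-2)$, and then $M\to\infty$. \QED

\section{The upper bound}

For the opposite bound we keep only configurations in which each group stays in its own corridor and all steps remain far apart.

\begin{theorem}\label{upper}
We have
\begin{equation}
\limsup_{w\to\infty}w^3\big(\sigma(u)-\sigma(0)-G(v)/w\big)\le A.
\end{equation}
\end{theorem}

\pr Let $n$ be a multiple of $M$. In the $j$th group, $j=0,1,\dots$, label the steps $1,\dots,M$ and use the coordinates
\begin{equation}
y_i(t)=w^{-1}(x_i(t)-vt)-jM .
\end{equation}
The prescribed endpoints at times $0$ and $L$ both satisfy $|y_i-(i-1/2)|\le1/w$. Define
\begin{equation}
\Omega_\delta=\{y:\ y_1>\delta,\ \ y_{i+1}-y_i>\delta,\ \ y_M<M-\delta\},\qquad
Q_b=\{y:\ |y_i-(i-1/2)|\le b\}.
\end{equation}

Let $R$ be large and let $m=\lceil Rw^2/\mu\rceil$. Call a run of $m$ blocks {\it good} if it meets these conditions:
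\begin{enumerate}
\item Its duration is between $(R-1)w^2$ and $2Rw^2$.
\item Each of its blocks has size at most $w^{1/4}$.
\item The point $y(t)$ stays in $\Omega_\delta$ and ends in $Q_{1/4}$.
\end{enumerate}
By Lemma \ref{brown}, Brownian motions started in $Q_{1/4}$ stay in $\Omega_0$ up to time $R$ and end in $Q_{1/8}$ with probability at least $ce^{-E_MR}$. Here $c$ does not depend on $R$, and
\begin{equation}
E_M=\frac{\pi^2D}{2M^2}\sum_{k=1}^Mk^2 .
\end{equation}
The probability that they stay in $\Omega_0$ but leave $\Omega_{2\delta}$ is at most $C\delta$. Choose $\delta$ small, depending on $R$. Then by Lemma \ref{donsker}, for large $w$, a run started anywhere in $Q_{1/4}$ is good with probability at least $\frac c4e^{-E_MR}$.

Require successive runs to be good until at most $3Rw^2$ units of time remain before $L$. This takes at most $L/((R-1)w^2)$ runs, and it leaves at least $Rw^2$ units of time. Finish with simple pieces that follow, to the nearest integer, straight lines to the prescribed endpoints. This keeps $y(t)$ in $\Omega_\delta$, and its probability is bounded below independently of $L$.

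Suppose every group behaves in this way. Then for large $w$ the steps stay away from the top and bottom of $\La$, and neighboring steps, in the same group or not, are at distance at least $w^{1/2}$. Indeed their heights at equal times differ by at least $\delta w$, while in time $w^{1/2}$ a step moves by at most $Cw^{3/4}$. Hence $\cA'$ occurs. Each step has at most $Lw^{1/4}$ moves, so
\begin{equation}
J\le CnLw^{1/4}e^{-\sqrt w/2}.
\end{equation}
The groups are independent. Theorem \ref{summary}, with $L=\lfloor nw\rfloor$ and $n\to\infty$, now gives
\begin{equation}
\sigma(u)-\sigma(0)\le\frac{G(v)}w+\frac{E_MR+C}{M(R-1)}\,w^{-3}+Ce^{-\sqrt w/2}.
\end{equation}
Let $w\to\infty$, then $R\to\infty$, and then $M\to\infty$. Since $E_M/M\to A$, the theorem follows. \QED

\noindent{\bf Proof }(of Theorem \ref{main}): Theorems \ref{lower} and \ref{upper} hold along every sequence on which $v$ converges. So, uniformly for $|v|\le3/2$,
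\begin{equation}
\sigma(u)=\sigma(0)+\frac{G(v)}w+\frac{\pi^2}{6G''(v)}\,\frac1{w^3}+o(w^{-3}).
\end{equation}
For $u=sn_\theta$ we have $v=\tan\theta$ and $1/w=s\cos\theta$. Put $\tau(\theta)=G(\tan\theta)\cos\theta$. Then
\begin{equation}
\kappa=\tau+\tau''=G''(v)/\cos^3\theta>0,
\end{equation}
and we obtain (\ref{PT}) for $|\tan\theta|\le3/2$, $|\theta|<\pi/2$. The rotations of this arc by multiples of $\pi/2$ overlap and cover the circle. The definitions of $\tau$ agree on the overlaps, because each is the derivative of $\sigma(sn_\theta)$ at $s=0$. \QED

\noindent{\bf Proof }(of Theorem \ref{facet}): By convexity the function
\begin{equation}
r(s,\theta)=\frac{\sigma(sn_\theta)-\sigma(0)}s-\tau(\theta)
\end{equation}
is nondecreasing in $s$. By (\ref{PT}) it is positive and asymptotic to $\pi^2s^2/6\kappa(\theta)$. So $F(a)=0$ if and only if $a\cdot n_\theta\le\tau(\theta)$ for all $\theta$, and then $u=0$ is the only equilibrium slope. The facet thus has support function $\tau$, which gives its boundary and its curvature.

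For $a=a_\theta+dn_\theta$ and $u=sn_{\theta'}$, the quantity maximized in (\ref{F}) is
\begin{equation}
s\big(a\cdot n_{\theta'}-\tau(\theta')-r(s,\theta')\big).
\end{equation}
Since $\kappa>0$ we have $a\cdot n_{\theta'}-\tau(\theta')\le d-c|\theta-\theta'|^2$, with equality at $\theta'=\theta$. Hence for small $d$ a maximizer has $s$ and $|\theta-\theta'|$ at most $C\sqrt d$. In this range the quantity is at most
\begin{equation}
ds-(1+o(1))\,\frac{\pi^2s^3}{6\kappa(\theta)},
\end{equation}
and it has this form at $\theta'=\theta$. Maximizing over $s$ gives (\ref{edge}).

For any $d>0$ we have $F(a)\le d|u|$ and $F(a)\ge cd\min(1,\sqrt d)$, so a small equilibrium slope forces $d$ to be small. By (\ref{edge}), the set in the last statement lies between two collars of the facet whose widths are $(1\pm o(1))\pi^2s^2/2\kappa(\theta)$. Arc length on the boundary of the facet is $\kappa\,d\theta$. The area is therefore asymptotic to $\pi^3s^2$. \QED

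\appendix
\section{Appendix}

\subsection{The thermodynamic limit}

The following fact is standard for convex potentials \cite{Sh}. The usual argument applies to (\ref{Z}).

\begin{lemma}\label{limit}
The limit $\sigma(u)$ exists along growing squares and along the parallelograms used above, with the same value. It is convex and has the symmetries of the lattice.
\end{lemma}

\pr Since $W\le1$ and $\sum_k\sup_{|t|\le1}W(k,t)<\infty$, summing along a spanning forest gives $Z_\La\le C^{|\La|}$.

Let $\La$ contain sets $\La_j$ at mutual distance at least $3$. Fix $h$ off $\bigcup_j\La_j$ to be any function with bounded gradient that agrees with the boundary condition. The weights $W(k,\cdot)$ are bounded below for bounded $k$. So $Z_\La$ is at least $\prod_jZ_{\La_j}$, taken with the induced boundary conditions, times a constant factor for each site of $\La$ outside the $\La_j$ and for each boundary site. The induced boundary conditions may be any that lie within a bounded distance of the plane $u\cdot p$.

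Filling large regions of either shape with copies of a fixed region of either shape gives the existence of the limit. It also shows that the limit does not depend on the shape or on the rounding, which gives the symmetries. Replacing the plane by a sawtooth with slopes $u',u''$ and long period gives convexity. \QED

\subsection{Estimates on Brownian motions}

Let $B_1,\dots,B_M$ be independent Brownian motions of variance $Dt$, and let $A=\pi^2D/6$.

\begin{lemma}\label{brown}
\begin{enumerate}
\item For $M\ge3$ the function (\ref{Xi}) satisfies
\begin{equation}
\limsup_{R\to\infty}R^{-1}\log\Xi(R)\le-3A(M-2).
\end{equation}
\item There is $c>0$ such that for all large $R$ and all $B(0)\in Q_{1/4}$,
\begin{equation}
\bP\big(B\mbox{ stays in }\Omega_0\mbox{ on }[0,R],\ B(R)\in Q_{1/8}\big)\ge ce^{-E_MR}.
\end{equation}
\end{enumerate}
\end{lemma}

\pr Consider $-(D/2)\Delta$ with Dirichlet conditions on the simplex $\{0<y_1<\dots<y_j<\ell\}$. Its eigenfunctions are the Slater determinants of sines. The lowest one is positive and has eigenvalue
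\begin{equation}\label{slater}
\frac{\pi^2D}{2\ell^2}\sum_{k=1}^jk^2\ \ge\ \frac{Aj^3}{\ell^2}.
\end{equation}
With $j=\ell=M$, the eigenfunction expansion of the heat kernel gives the second statement.

For the first, consider $-(D/2)\Delta+2A(y_M-y_1)$ with Dirichlet conditions on $\{y_1<\dots<y_M\}$. Drop the derivatives in $y_1$ and $y_M$, and apply (\ref{slater}) to the other variables with $\ell=y_M-y_1$. The operator is bounded below by
\begin{equation}
\min_{\ell>0}\Big(\frac{A(M-2)^3}{\ell^2}+2A\ell\Big)=3A(M-2).
\end{equation}
In (\ref{Xi}), the paths with $|B(R)-B(0)|>R^2$ contribute at most $Ce^{-cR^3}$. For the others we use the Feynman-Kac formula. The kernel for the first unit of time is bounded in $L^2$, and the indicator of a ball of radius $R^2$ has $L^2$ norm at most $CR^M$. So these paths contribute at most $CR^Me^{-3A(M-2)(R-1)}$. \QED

\end{document}
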